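\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbf G}
\newcommand{\f}{\mathbf f}
\newcommand{\X}{\mathcal X}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Gal}{\operatorname{Gal}}

\title{A subspace theorem for values of $G$-functions\\
at small algebraic points}
\author{Claude}
\date{Autonomous unpublished manuscript}
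\begin{document}
\maketitle

\begin{abstract}
We extend Schmidt's Subspace Theorem, with an arbitrarily small loss in
the exponent, to linear forms whose coefficients are polynomials in values
of arbitrary $G$-functions. The arguments may be any algebraic numbers of
bounded degree and large height $H$ with modulus at most $H^{-\delta}$.
The constant $\delta>0$ is unrelated to the loss. Nothing is assumed about
the other conjugates of the arguments or about the independence of the
functions. In this range the irrationality exponents of logarithms of
algebraic numbers, of their quotients, and of all other irrational real
$G$-values tend to $2$. Mahler's exponents and homogeneous linear forms in
logarithms also satisfy nearly optimal bounds. The geometric input is a
Roth lemma along the leaves of a linear connection, whose exceptional
locus does not depend on the auxiliary polynomial.
\end{abstract}

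\section{Introduction}\label{sec:introduction}
Roth's theorem \cite{roth} and Schmidt's Subspace Theorem \cite{schmidt}
show that algebraic numbers have the same exponents of linear
approximation as almost all numbers. Logarithms and other periods are
expected to behave in the same way.

In 1929 Siegel \cite{siegel} introduced the $G$-functions, which include
logarithms, polylogarithms, and Gauss hypergeometric functions with
rational parameters. Galochkin \cite{galochkin} and Bombieri
\cite{bombieri} proved independence results for their values near the
origin. In 1985 D.~V. and G.~V.~Chudnovsky \cite{CC85} established
Galochkin's denominator condition in general. They also gave nearly
optimal measures for the full set of values of a system with rational
coefficients, at points $a/b$ where $|a|$ is a very small power of $b$.
Zudilin \cite{zudilin} treated individual values, under hypotheses on the
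system, by graded Pad\'e approximation. In these arguments the permitted
size of $a$ shrinks as the exponent approaches its optimal value. At an
algebraic point, taking a norm multiplies the exponent by the degree.

In 2026 OpenAI \cite{pi} proved that $\pi$ has irrationality exponent $2$,
and Liu, Jiang and Zhang \cite{LJZ} proved the same for logarithms of
positive rational numbers. They point to the conjugate determinants as the
obstacle for algebraic arguments \cite[Section 8]{LJZ}.
G.~V.~Chudnovsky \cite{C1} obtained the upper bound $2d$ for a logarithm of
an algebraic number of degree $d$, the bound $3$ for a quotient of
logarithms of rational numbers, and the bound $2+\eps$ for powers of
$\log(1+1/b)$ with $b$ large. The bound $2d$ was later replaced by one
involving the multiplicative rank of the conjugates \cite{C2}. For
homogeneous forms in $n$ logarithms, the exponent in \cite{CC26} is
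$n-1+\varrho$, where $\varrho\geq1$ is such a rank; the expected exponent is
$n-1$. OpenAI has since announced a proof of Schanuel's conjecture and an
estimate for polynomials in $\pi$; see the account in \cite{feng}. Neither
is used here.

We remove the losses caused by conjugates, quotients and large numerators,
for all $G$-functions, at points near the origin. Regard $\Qb$ as a subfield
of $\C$. A \emph{$G$-function} is a series $\sum a_kz^k\in\Qb[[z]]$ that
satisfies a nonzero linear differential equation over $\Qb(z)$, and for
which the conjugates of $a_k$ and the common denominator of
$a_0,\ldots,a_k$ grow at most exponentially. Write $h$ for the absolute
logarithmic Weil height and $|\cdot|$ for the maximum norm. A tuple $x$ of
nonzero algebraic numbers is \emph{$\delta$-small} if
\[
 |x|\leq e^{-\delta h(x)}.
\]

\begin{theorem}[Subspace theorem for $G$-values]\label{thm:main}
Fix $G$-functions $f_1,\ldots,f_r$, positive integers $n,d$, and real
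numbers $\delta,\eps>0$. There is a number $h_0$ with the following
property. Let $K\subset\C$ be a number field of degree at most $d$, and let
$x\in K^r$ be $\delta$-small with $h(x)\geq h_0$. Let $L_1,\ldots,L_n$ be
linearly independent linear forms in $n$ variables, whose coefficients are
polynomials over $K$ of degree at most $d$ in $f_1(x_1),\ldots,f_r(x_r)$.
Then the nonzero solutions $b\in\Z^n$ of
\[
 |L_1(b)\cdots L_n(b)|\leq|b|^{-\eps}
\]
lie in finitely many proper subspaces of $\Q^n$.
\end{theorem}

The threshold $h_0$ does not depend on the heights of the polynomials, and
constant polynomials give Schmidt's theorem. For a real irrational $\xi$,
let $\mu(\xi)$ be the supremum of the $\nu$ for which $|\xi-p/q|<q^{-\nu}$
has infinitely many solutions. Theorem~\ref{thm:main} gives, for example,
\[
 \mu(\log\alpha)\leq2+\eps,\qquad
 \mu\Bigl(\frac{\log\alpha}{\log\beta}\Bigr)\leq2+\eps
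\]
for all multiplicatively independent real algebraic $\alpha,\beta$ of
bounded degree such that $(\alpha-1,\beta-1)$ is $\delta$-small and has
large height. Since $h_0$ depends on $\eps$, we do \emph{not} obtain the
conjectured equality $\mu(\log\alpha)=2$ for a fixed algebraic $\alpha$.

The connection with \cite{LJZ} is as follows. That paper uses $m$ additive
coordinates with separated weights, all satisfying $dX_i=dY/Y$. The additive
group is the differential Galois group of the logarithm, and we use $m$
copies of the Galois group of a general system. From \cite{pi,LJZ} we take
the high order of differentiation along a common leaf, the local length
comparison, and the truncation of each series according to its weight.
In our construction the group coordinates hold the targets constant along
the leaves, and the approximations occupy separate variables. Auxiliary
variables play a related role in graded Pad\'e approximation
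\cite{CC85,FR}. Nonvanishing comes from heights, as in Faltings's product
theorem \cite{faltings}, and the general plan is that of Schmidt
\cite{schmidt}.

\paragraph{Proof outline.}
We construct a nonzero algebraic number that violates the product formula.
\begin{enumerate}
\item \textit{Fix a base variety.}
Suppose that exceptional approximations exist at a sequence of points $x$
of increasing height. List all conjugates of each point. A subsequence of
these lists is generic in a fixed variety, and a cover $W$ of it carries a
connection.

\item \textit{Construct an auxiliary polynomial.}
Choose $m$ exceptional rational hyperplanes at separated scales. Truncating
the $G$-functions turns the targets into regular functions on $W$.
Siegel's lemma gives a polynomial that vanishes to almost the average order
along the targets of every conjugate. The conjugates and the constant
$\delta$ cost a factor polynomial in $m$, against an exponential saving.

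\item \textit{Find a nonzero jet.}
Theorem~\ref{thm:NV} gives a nonzero Taylor coefficient of small weight
along the leaf. Galochkin's condition bounds its denominator.

\item \textit{Bound the jet at every embedding.}
Each embedding permutes the list of conjugates, so some entries of the
image are the small numbers $x_j$. The jet is therefore small at all
archimedean places, and the degree does not enter the exponent.

\item \textit{Pass from hyperplanes to subspaces.}
The geometry of numbers completes the proof.
\end{enumerate}

\paragraph{Organization.}
Part~\ref{part:geometry} proves the nonvanishing theorem.
Part~\ref{part:main} deduces Theorem~\ref{thm:main} from it.
Part~\ref{part:consequences} gives applications and describes the limits of
the method.

\part{The nonvanishing theorem}\label{part:geometry}
\section{A Roth lemma along a connection}\label{sec:geometry}
\paragraph{Notation.}
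The height of a polynomial, or of a finite family of polynomials, is the
height of the affine vector of all coefficients. The height $h(V)$ of a
rational subspace is $\log|p|$, where $p$ is its primitive Pl\"ucker vector.

Let $W$ be an irreducible variety with coordinate ring
$\Qb[t_1,\ldots,t_e,1/\Delta(t),\vartheta]$, where $\vartheta$ is a root of
a monic irreducible polynomial over $\Qb[t]$ whose discriminant divides
$\Delta$. Put $w=(t,1/\Delta,\vartheta)$. The $t_a$ are local coordinates
everywhere, and $w(\tau)$ denotes the point near $w$ with coordinates
$t+\tau$.

Let $\G$ be a connected linear algebraic group of dimension $\rho$ over
$\Qb$. Let $\omega$ be a regular one-form on $W$ with values in
$\operatorname{Lie}\G$, such that $dg=-g\omega$ is integrable. The leaf
through $(w,g)$ is $\tau\mapsto(w(\tau),g\Gamma(w,\tau))$, where
\[
 \Gamma(w,\tau)=\sum_k\Gamma_k(w)\tau^k,\qquad\Gamma_0=1.
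\]
For a multi-index, $|k|$ is the sum of its entries. We make two assumptions.
\begin{itemize}
\item[(T)] Extend the leaves to $W\times\G\times\A^n$ by keeping the last
factor constant. Every irreducible closed subvariety that dominates $W$ and
is invariant under this foliation has the form $W\times\G\times Z'$.
\item[(G)] The entries of $\Gamma_k$ are polynomials in $w$ of degree
$O(|k|)$, and the family $(\Gamma_k)_{|k|\leq J}$ has height $O(J)$.
\end{itemize}

The variety $\G$ is rational. Choose an isomorphism $s\mapsto g(s)$ from an
open set $\U\subset\A^\rho$ onto an open subset of $\G$, with $g(0)=1$.
In this chart, right translation by $\Gamma$ is
\[
 s\star\Gamma=P(s,\Gamma)/P_0(s,\Gamma),\qquad P_0(0,1)=1,
\]
with fixed polynomials in $s$ and the matrix entries. We use the same
formula for matrices outside $\G$. Shrink $\U$ so that $P_0(s,1)\ne0$ on it.
Let $K_0$ be a number field of definition for all these data.

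Put $\X=W\times(\U\times\A^n)^m$. Its \emph{affine coordinates} are the
entries of $t$, which form block $0$, and those of $(s_i,X_i)$, which form
block $i$. Given positive integers $N=d_0,d_1,\ldots,d_m$, assign to the
monomial $\tau^ku^\beta v^\gamma$, with exponent $\kappa=(k,\beta,\gamma)$,
the weight
\[
 \wt\kappa=\frac{|k|}N+\sum_{i=1}^m\frac{|\beta_i|+|\gamma_i|}{d_i}.
\]
At a point $p=(w,(s_i,X_i)_i)$ we use the local coordinates
\begin{equation}\label{eq:chart}
 (\tau,u,v)\longmapsto
 \Bigl(w(\tau),\bigl(s_i\star\Gamma(w,\tau)+u_i,\ X_i+v_i\bigr)_i\Bigr).
\end{equation}
The index $\ind_pF$ is the least weight occurring in the expansion of $F$ in
these coordinates.

\begin{theorem}[Nonvanishing along the leaves]\label{thm:NV}
Assume \textup{(T)} and \textup{(G)}, and fix integers $m,B\geq1$ and
$n\geq2$. There are a constant $C_*$ and a proper closed subset
$W^*\subset W$ with the following property. Suppose that
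$d_{i-1}\geq C_*d_i$ for $1\leq i\leq m$. Let $F\in\Z[t,s,X]$ be nonzero,
with $h(F)\leq BN$, of degree at most $N$ in each $t_a$, of degree at most
$Bd_i$ in each entry of $s_i$, and homogeneous of degree $d_i$ in $X_i$.
Let $V_1,\ldots,V_m\subset\A^n$ be rational linear hyperplanes with
$d_ih(V_i)\geq C_*N$. Then, for every $w_0\in W(\Qb)\setminus W^*$, we have
$\ind_pF\leq1$ at some point $p$ of
\[
 \Pi=\{w_0\}\times\prod_{i=1}^m(\{0\}\times V_i).
\]
\end{theorem}

The set $W^*$ is independent of $F$, the degrees and the hyperplanes.
In this section, $C$ denotes constants depending only on the connection,
the chart, and $m,n,B$.

\subsection{The jet polynomials}
Put $\Gamma^{(i)}=\sum_{|k|\leq N/d_i}\Gamma_k(w)\tau^k$, and define
polynomials $\Theta_\kappa(w,s,X)$ over $K_0$ by
\begin{equation}\label{eq:jets}
 \sum_\kappa\Theta_\kappa\,\tau^ku^\beta v^\gamma
 =\prod_iP_0(s_i,\Gamma^{(i)})^{\rho Bd_i}\,
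 F\Bigl(t+\tau,\bigl(s_i\star\Gamma^{(i)}+u_i,\ X_i+v_i\bigr)_i\Bigr).
\end{equation}

\begin{lemma}[Truncated jets]\label{lem:jets}
The following statements hold.
\begin{enumerate}
\item[(a)] The family $(\Theta_\kappa)_{\wt\kappa\leq1}$ has height at most
$CN$, degree at most $Cd_i$ in $(s_i,X_i)$, and degree at most $C_0N$ in
$w$. The constant $C_0$ is independent of $m$ and $B$.
\item[(b)] At each $p\in\X$, the terms of least weight in \eqref{eq:jets}
are those of $F$ in the coordinates \eqref{eq:chart}, multiplied by
$\prod_iP_0(s_i,1)^{\rho Bd_i}$.
\item[(c)] $\ind_p\Theta_\kappa\geq\ind_pF-\wt\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
The right side of \eqref{eq:jets} is a polynomial of degree at most $Cd_i$
in $\Gamma^{(i)}$, which has height at most $CN/d_i$ by (G). The height bound
follows from the submultiplicativity of the Gauss and $\ell^1$ norms. Since
$\Gamma_0=1$, the coefficient of $\tau^k$ in any product of entries of the
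$\Gamma^{(i)}$ has degree $O(|k|)$ in $w$, whatever the number of factors.
As $|k|\leq N$, this proves (a).

Every term of $\Gamma-\Gamma^{(i)}$ has weight greater than $1/d_i$. Thus
truncation changes $u_i$ only by terms of greater weight than $u_i$.
This gives (b).

For (c), let $p'$ be a variable point with coordinates $(\tau',u',v')$ at
$p$, and write \eqref{eq:jets} at $p'$. The argument of $F$ then has
coordinates $(\tau+\tau',u'',v+v')$ at $p$. Because
\[
 \Gamma(w,\tau')\,\Gamma(w(\tau'),\tau)=\Gamma(w,\tau'+\tau),
\]
the entries of $u_i''$ lie in the ideal generated by those of $u_i,u_i'$ and
by the $\tau^k$ with $|k|>N/d_i$. Give the primed variables the same weights
as the unprimed ones. Every term of the resulting series has weight at least
$\ind_pF$. Taking the coefficient with exponent $\kappa$ proves (c).
\end{proof}

\subsection{The persistent component}
We use two standard results. The first is Schmidt's generalized Roth lemma
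\cite[Lemma 7.5.19]{BG}: given $m,n$ and $\theta>0$, there is $C_1$ with the
following property. Let $F_0(X_1,\ldots,X_m)\ne0$ have multidegree
$(d_1,\ldots,d_m)$, and suppose that
\begin{equation}\label{eq:roth}
 d_i\geq C_1d_{i+1}\quad(1\leq i<m),\qquad
 d_ih(V_i)\geq C_1\bigl(h(F_0)+d_1\bigr)\quad(1\leq i\leq m).
\end{equation}
Then some $\partial_X^\gamma F_0$ with $\sum_i|\gamma_i|/d_i\leq\theta$ is not
identically zero on $\prod_iV_i$.

The second is the geometric and arithmetic B\'ezout inequality, in the form
used for the product theorem; see \cite[Section 2]{faltings} and
\cite[Sections 2--3]{evertse}. For a set $I$ of coordinates, put
$d_I=\prod_id_i^{\,n_i}$, where $I$ has $n_i$ members in block $i$.

\begin{lemma}[B\'ezout bounds]\label{lem:bezout}
Let $Z$ be an irreducible component of the zero scheme in $\X$ of a family
of polynomials over $K_0$ with the bounds of Lemma~\ref{lem:jets}(a). Let
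$\ell$ be the length of that scheme at the generic point of $Z$. Suppose
that the affine coordinates outside a set $I$ form a transcendence basis on
$Z$. Then
\begin{equation}\label{eq:bezout}
 \ell\leq Cd_I.
\end{equation}
Suppose also that $t_b\in I$, and that the irreducible relation $R$ over
$K_0$ between $t_b$ and this basis involves only $t$. Normalize one of its
coefficients to be $1$. Then
\begin{equation}\label{eq:arithmetic-bezout}
 \ell\,\bigl(\deg R+h(R)\bigr)\leq Cd_I.
\end{equation}
\end{lemma}

We recall how this form is obtained. Close $\X$ in the product of a
projective space for $w$ and a projective line for each affine coordinate.
Intersect successively with $|I|$ linear combinations of the polynomials,
with integer coefficients of size $N^{O(1)}$, keeping only the components
that contain a $K_0$-conjugate of $Z$. The final cycle contains $Z$ with
multiplicity at least $\ell$. Its degree with respect to the lines outside
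$I$ is at most $Cd_I$, also after exchanging one coordinate of block $0$ for
$t_b$. Its height with respect to the lines outside $I\setminus\{t_b\}$ is at
most $CN\cdot d_I/N$. The projection formula gives both assertions.

Suppose now that $\ind_pF>1$ throughout $\Pi$. Put $D=\dim\X$ and
$\theta=1/(D+1)$. For $1\leq j\leq D+1$, let $Y_j\subset\X$ be the scheme
defined by the $\Theta_\kappa$ with $\wt\kappa\leq j\theta$. By
Lemma~\ref{lem:jets}(b), its points are those where $F$ has index greater
than $j\theta$. Choose irreducible components $Z_j$ of $Y_j$ with
\[
 \Pi\subset Z_{D+1}\subset\cdots\subset Z_1\ne\X.
\]
Two consecutive ones coincide, say $Z_j=Z_{j+1}=Z$. Let $c$ be the
codimension of $Z$ and $\ell$ the length of $Y_j$ along it.

Fix a general point $p$ of $Z$, and put $\mathcal N=T_p\X/T_pZ$. Let $I'$ be a
set of $c$ of the local coordinates \eqref{eq:chart} whose directions form a
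basis of $\mathcal N$. Setting the other local coordinates to zero gives a
transverse slice. Since $Y_j$ is Cohen--Macaulay at $p$, it meets the slice
with length $\ell$. By Lemma~\ref{lem:jets}(c), the equations of $Y_j$ have
index greater than $\theta$ at $p$. Hence $\ell$ is at least the number of
monomials in the variables of $I'$ of weight at most $\theta$. Comparing
with the volume of a simplex, as in \cite[Lemma 3]{LJZ}, we obtain
\begin{equation}\label{eq:length}
 \ell\geq\frac{\theta^c}{c!}\,d_{I'}.
\end{equation}

Write $E_0\subset T_p\X$ for the tangent space to the leaf, which is spanned
by the $\tau$-directions. For $i\geq1$, write $E_i$ for the span of the
directions of block $i$. These last directions are the same for the affine
and the local coordinates.

\subsection{The projection to the base}
\paragraph{Components that do not dominate $W$.}
Choose a transcendence basis for the image of $Z$ among the $t_a$, and
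complete it to one for $Z$ using blocks $1,\ldots,m$. Let $I$ be its
complement among the affine coordinates. Then $I$ contains some $t_b$, and
the relation $R$ of Lemma~\ref{lem:bezout} involves only $t$.

Let $I'$ be the corresponding set of local coordinates. Its directions form
a basis of $\mathcal N$. Indeed, suppose that a combination of them is
tangent to $Z$. Its projection is tangent to the image of $Z$ and kills a
transcendence basis of that image, so the projection is zero. The vector
therefore has no $\tau$-component. It then kills the whole transcendence
basis of $Z$, and so it is zero.

Thus $d_{I'}=d_I$. By \eqref{eq:arithmetic-bezout} and \eqref{eq:length},
$\deg R+h(R)\leq C$. There are only finitely many such polynomials over
$K_0$. Let $W^*$ be the union of their zero sets in $W$. Since
$\Pi\subset Z$, this case forces $w_0\in W^*$.

\paragraph{Components that dominate $W$.}
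For $1\leq i\leq m$, let $a_i$ and $b_i$ be the dimensions of the images in
$\mathcal N$ of $E_i+\cdots+E_m$ and of $E_0+\cdots+E_{i-1}$, respectively.
Then $a_i+b_i\geq c$, and dominance gives $a_1=c$.

Choose a basis $I$ of $\mathcal N$ among the affine coordinate directions,
taking as many as possible from block $m$, then from block $m-1$, and so on.
Its complement is a transcendence basis on $Z$. Choose $I'$ among the local
directions in the opposite order, starting with block $0$. Then
\eqref{eq:bezout} and \eqref{eq:length} give
\[
 \prod_{i=1}^m\Bigl(\frac{d_{i-1}}{d_i}\Bigr)^{a_i+b_i-c}
 =\frac{d_{I'}}{d_I}\leq C.
\]
If $C_*>C$, every exponent is zero. So $E_0$ has zero image, and
$\mathcal N$ is the direct sum of the images of $E_1,\ldots,E_m$. Hence
\begin{equation}\label{eq:splitting}
 T_pZ=E_0\oplus\bigoplus_{i=1}^m(T_pZ\cap E_i).
\end{equation}

Project $Z$ to $W$ and its $i$th block, and take the closure in
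$W\times\G\times\A^n$. This variety dominates $W$ and is invariant under the
foliation. By (T) it equals $W\times\G\times Z_i'$, and
\eqref{eq:splitting} gives $\rho+\dim Z_i'=\dim(T_pZ\cap E_i)$. Comparing
dimensions yields
\[
 Z=W\times\prod_i(\U\times Z_i'),\qquad V_i\subset Z_i'.
\]
Therefore every $\partial_X^\gamma F$ with $\sum_i|\gamma_i|/d_i\leq\theta$
vanishes on $\prod_iV_i$, identically in $t$ and $s$. The same holds for each
nonzero coefficient $F_0(X)$ of $F$ as a polynomial in $t,s$. But
$h(F_0)\leq BN$, so \eqref{eq:roth} holds when $C_*\geq C_1(B+1)$. This
contradicts the generalized Roth lemma and proves Theorem~\ref{thm:NV}.
\qed

\part{Proof of the main theorem}\label{part:main}
\section{Parameters for a fixed differential system}\label{sec:parameters}
\subsection{The statement for hyperplanes}
The coefficients of a $G$-function lie in a number field. Expanding them in
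a basis writes the function as a linear combination of $G$-functions with
rational coefficients. Apply this to $f_1,\ldots,f_r$. Let the column vector
$\f\in\Q[[z]]^{r_0}$ list the resulting nonzero functions and their
derivatives below the orders of their minimal equations. Then
$\f'=\mathsf A\f$, where $\mathsf A$ is a direct sum of companion matrices
over $\Q(z)$.

Define $\mathsf A_k$ by $y^{(k)}=\mathsf A_ky$ for all solutions $y$, and let
$\Delta_0\in\Z[z]$ clear the denominators of $\mathsf A$. The Chudnovskys'
theorem \cite{CC85}, \cite[Chapter VIII]{DGS} says that the polynomial
matrices
\begin{equation}\label{eq:galochkin}
 \Delta_0^k\mathsf A_k/k!\qquad(0\leq k\leq J)
\end{equation}
have a common denominator of size $e^{O(J)}$. The recursion
$\mathsf A_{k+1}=\mathsf A_k'+\mathsf A_k\mathsf A$ shows that their degrees
are $O(k)$ and their coefficients are of size $e^{O(k)}$.

Given $K$ and $x\in K^r$, call a number \emph{admissible} if it is a
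polynomial over $K$ of degree at most $d$ in the entries of
$\f(x_1),\ldots,\f(x_r)$. Call a linear form admissible if its coefficients
are. We may assume $\delta\leq1$.

\begin{proposition}[Exceptional hyperplanes]\label{prop:hyperplanes}
Fix $\f,r,n,d,\delta,\eps$, with $n\geq2$. Let $K$ be Galois of degree at most
$d$, and let $x\in K^r$ be $\delta$-small, with $h(x)$ sufficiently large in
terms of the fixed data. Let $L_1,\ldots,L_n$ be independent admissible
forms. Then the following holds for all sufficiently large $Q$. If
\begin{equation}\label{eq:box}
 Q^{-1}\leq A_j\leq Q,\qquad A_1\cdots A_n\leq Q^{-\eps},
\end{equation}
and a hyperplane $V$ is spanned by integer vectors $b$ with
$|L_j(b)|\leq A_j$ for all $j$, then $h(V)<\eps\log Q$.
\end{proposition}

We prove this in Sections~\ref{sec:parameters}--\ref{sec:analytic}. Suppose
that it fails for a sequence of points $x$ with $h(x)\to\infty$. The fields
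and the forms may vary with $x$.

\subsection{The base and its connection}
We may assume that $[K:\Q]$ is constant along the sequence. To each $x$
attach the list $z$ of all $\sigma x_j$, for $\sigma\in\Gal(K/\Q)$ and
$1\leq j\leq r$. Let $W_0$ be a minimal Zariski closed set containing
infinitely many of these lists, and keep only those lists. Then $W_0$ is
irreducible, and each proper closed subset contains only finitely many of
them. Since $0\ne x_j\to0$ and the degrees are bounded, $h(x_j)\to\infty$.
So no coordinate $z_l$ is constant on $W_0$.

Put $\Omega=\bigoplus_l\mathsf A(z_l)\,dz_l$, and consider the integrable
system $dY=-Y\Omega$ for invertible block diagonal matrices. We apply
Picard--Vessiot theory \cite[Chapter 1 and Appendix D]{PS} over the
algebraic closure of $\Qb(W_0)$. A maximal differential ideal defines a coset
$\G S$, where the Galois group $\G$ is connected and defined over $\Qb$, and
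$S=\bigoplus_lS_l$ has algebraic entries.

Choose $W$ as in Section~\ref{sec:geometry}, with a dominant generically
finite map to $W_0$, such that $S$, $S^{-1}$ and all $1/\Delta_0(z_l)$ are
regular on $W$. The substitution $Y=gS$ turns the system into
$dg=-g\omega$ on $W\times\G$. In particular,
\begin{equation}\label{eq:first-integral}
 g_lS_l(w)\,\f(z_l(w))\quad\text{is constant along the leaves}
\end{equation}
wherever $z_l$ lies in the disc of convergence of $\f$.

\begin{lemma}\label{lem:connection}
This connection satisfies \textup{(T)} and \textup{(G)}.
\end{lemma}

\begin{proof}
The differential ring $\Qb(W)[\G]$ is simple, with constants $\Qb$. Every
differential ideal of a polynomial ring over it, in variables $X$ with zero
derivatives, is therefore generated by elements of $\Qb[X]$. This is (T).

Put $z_l'=z_l(w(\tau))$. Taylor's formula at $z_l'$ gives
\[
 \Gamma(w,\tau)=S(w)\Bigl(\bigoplus_l\sum_{k\geq0}
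 \frac{\mathsf A_k(z_l')}{k!}\,(z_l-z_l')^k\Bigr)S(w(\tau))^{-1}.
\]
The map $t$ is \'etale, so Eisenstein's estimate for implicit functions
applies to $w(\tau)$. For $k\ne0$ and a fixed integer $c_1$, the coefficient
of $\tau^k$ is $c_1^{-|k|}$ times a polynomial in $w$ of degree $O(|k|)$. The
coefficients of this polynomial are algebraic integers with conjugates of
size $e^{O(|k|)}$. Only the terms $k\leq J$ in the display contribute to
order $J$ in $\tau$. Substitution in \eqref{eq:galochkin} now gives (G).
\end{proof}

All but finitely many of the lists lift to points $w_0\in W(\Qb)$ of bounded
degree with $h(w_0)=O(h(x))$, since each coordinate of $w$ satisfies a fixed
algebraic equation over $\Qb(W_0)$. Enlarge $K$ to a Galois field of bounded
degree containing $K_0$ and the coordinates of $w_0$. Every
$\sigma\in\Gal(K/\Q)$ permutes the list $z(w_0)$. Hence there are indices
$l(\sigma,j)$ with
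\begin{equation}\label{eq:indices}
 \sigma\bigl(z_{l(\sigma,j)}(w_0)\bigr)=x_j\qquad(1\leq j\leq r).
\end{equation}

\subsection{The point, the hyperplanes, and the degrees}
The choices are made in the following order.
\begin{enumerate}
\item Constants $C$ depend only on the data of the proposition and on the
sequence, variety, connection and chart just fixed. Put $\eps_1=\eps/(4n)$.
\item Choose $m$ large in terms of these constants. Constants $C_m$ may also
depend on $m$.
\item Choose one point $x$ of the sequence, with $\Lambda=h(x)$ large in
terms of the $C_m$, and with $w_0\notin W^*$. Here $W^*$ comes from
Theorem~\ref{thm:NV}, with the value $B=B(m)$ of Lemma~\ref{lem:siegel}.
Constants $C_x$ and symbols $O_x$ may also depend on $x$, $K$ and the forms.
\item Choose counterexamples $(Q_i,(A_{ij})_j,V_i)$ for $1\leq i\leq m$.
Writing $q_i=\log Q_i$, take $q_1$ large in terms of the $C_x$ and
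$q_{i+1}\geq2C_*q_i$. Let $b_{i1},\ldots,b_{i,n-1}$ be independent integer
vectors in $V_i$ with $|L_j(b_{ik})|\leq A_{ij}$.
\item Take $H$ large in terms of all preceding choices, and set
\[
 N=\lfloor H/\Lambda\rfloor,\qquad d_i=\lfloor H/q_i\rfloor,\qquad
 J_i=\lceil6q_i/(\delta\Lambda)\rceil.
\]
\end{enumerate}
We then have
\begin{equation}\label{eq:sizes}
 H/2\leq d_iq_i\leq H,\qquad d_iJ_i\leq CN,\qquad C_x(d_1+\log H)\leq N.
\end{equation}
Also $d_{i-1}\geq C_*d_i$ and $d_ih(V_i)\geq\eps H/2\geq C_*N$. So the degrees
and hyperplanes satisfy the hypotheses of Theorem~\ref{thm:NV}.

\section{An auxiliary polynomial and a lower bound}\label{sec:arithmetic}
Let $M_0$ be the adjugate of the coefficient matrix $L$ of the forms, so that
$L_j(M_0U)=(\det L)U_j$. Write $M_0=\mathsf M(\f(x_1),\ldots,\f(x_r))$, where
$\mathsf M$ is a matrix of polynomials over $K$ of degree at most $nd$.
Let $\f_i$ be the Taylor polynomial of $\f$ of degree less than $J_i$, and put
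\[
 R_l(w,s)=S_l(w_0)^{-1}g_l(s)S_l(w).
\]
For $\sigma\in\Gal(K/\Q)$, define
\begin{equation}\label{eq:targets}
 M_{\sigma,i}(w,s)=D_0(s)\,(\sigma^{-1}\mathsf M)
 \Bigl(\bigl(R_l(w,s)\,\f_i(z_l(w))\bigr)_{l=l(\sigma,1),\ldots,l(\sigma,r)}
 \Bigr).
\end{equation}
Here $D_0$ is a fixed polynomial with $D_0(0)=1$ that clears the denominators
coming from $g(s)$. The entries of $M_{\sigma,i}$ are polynomials over $K$ of
degree at most $CJ_i$ in $w$ and at most $C$ in $s$. Their height is at most
$CJ_i+C_x$.

For $F$ homogeneous of degree $d_i$ in each $X_i$, write
\begin{equation}\label{eq:expansion}
 F\bigl(t,(s_i,M_{\sigma,i}(w,s_i)U_i)_i\bigr)
 =\sum_\alpha c_{\sigma,\alpha}(w,s)\,U^\alpha,\qquad|\alpha_i|=d_i.
\end{equation}
Call $\alpha$ \emph{atypical} if
$\sum_{i,j}\alpha_{ij}\log A_{ij}>-\eps_1mH$.

\begin{lemma}[The auxiliary polynomial]\label{lem:siegel}
There are an integer $B\leq Cm$, independent of $x$, and a polynomial $F$
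satisfying the hypotheses of Theorem~\ref{thm:NV}, such that
$c_{\sigma,\alpha}$ vanishes on $W\times\U^m$ for every $\sigma$ and every
atypical $\alpha$.
\end{lemma}

\begin{proof}
Choose the $\alpha_i$ independently and uniformly. The variable
$\sum_j\alpha_{ij}\log A_{ij}$ lies in $[-H,H]$. By symmetry and
\eqref{eq:box}, its mean is
\[
 \frac{d_i}n\sum_j\log A_{ij}\leq-2\eps_1H.
\]
Hoeffding's inequality shows that the proportion of atypical $\alpha$ is at
most $\exp(-\eps_1^2m/2)$.

Allow degree $N$ in each $t_a$ and degree $md_i$ in each entry of $s_i$.
The number of unknown coefficients is
\[
 \mathfrak N=(N+1)^e\prod_i(md_i+1)^\rho\binom{d_i+n-1}{n-1}.
\]
By \eqref{eq:sizes}, each $c_{\sigma,\alpha}$ has degree at most $CmN$ in $w$,
and at most $(m+C)d_i$ in each entry of $s_i$. Multiply it by a power of
$\Delta$ of exponent at most $CmN$, and reduce modulo the equation of
$\vartheta$. The result has degree at most $CmN$ in $t$ and bounded degree in
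$\vartheta$. Equate its coefficients to zero, and expand these equations in a
basis of $K$ over $\Q$. The total number of rational equations is at most
\[
 C\,[K:\Q]^2\,m^e\,(1+C/m)^{\rho m}\exp(-\eps_1^2m/2)\,\mathfrak N
 \leq\mathfrak N/2,
\]
by the choice of $m$. Their height is at most
\[
 CmN+C\sum_id_i(J_i+C_x)\leq CmN,
\]
with a larger $C$ on the right. Siegel's lemma gives a nonzero integer
solution of height at most $CmN$.
\end{proof}

By Theorem~\ref{thm:NV} and Lemma~\ref{lem:jets}(b), some $\Theta_\kappa$ with
$\wt\kappa\leq1$ is not identically zero on $\Pi$. Choose such a
$\kappa=(k,\beta,\gamma)$ of least weight. Let $\Xi\in K$ be a nonzero
coefficient of
\[
 \Theta_\kappa\Bigl(w_0,\bigl(0,\ \textstyle\sum_{a=1}^{n-1}
 \lambda_{ia}b_{ia}\bigr)_i\Bigr)
\]
as a polynomial in the $\lambda_{ia}$.

The $b_{ia}$ are integer vectors, so they contribute nothing at the finite
places. By Lemma~\ref{lem:jets}(a), the normalized sum of $\log|\Xi|_v$ over
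those places is at most $C_mN+C_0Nh(w_0)$. Since $h(w_0)\leq C\Lambda$, the
product formula gives
\begin{equation}\label{eq:lower}
 \frac1{[K:\Q]}\sum_\sigma\log|\sigma\Xi|\geq-CH-C_mH/\Lambda.
\end{equation}

\section{The analytic bound and the contradiction}\label{sec:analytic}
Fix $\sigma\in\Gal(K/\Q)$. A superscript $\sigma$ means that $\sigma$ has been
applied to all coefficients. This fixes $F$, $\f$ and $\mathsf A$. Thus
\eqref{eq:first-integral} also holds for the conjugate connection on
$W^\sigma$. Put
\[
 w=(\sigma w_0)(\tau),\qquad
 s_i=0\star^\sigma\Gamma^\sigma(\sigma w_0,\tau)+u_i,\qquad
 X_i=\sum_a\lambda_{ia}b_{ia}+v_i,
\]
and let $\Psi(\tau,u,v,\lambda)$ be the value of $F$ at this point. By the
minimality of $\wt\kappa$ and Lemma~\ref{lem:jets}(b), $\sigma\Xi$ is a Taylor
coefficient of $\Psi$, with exponent $\kappa$ in $(\tau,u,v)$.

We bound $\Psi$ on the polydisc
\begin{equation}\label{eq:polydisc}
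 |\tau|\leq e^{-C_2\Lambda},\qquad|u_i|,|v_i|\leq Q_i^{-3},\qquad
 |\lambda|\leq1.
\end{equation}
The functions $w$ and $\Gamma^\sigma$ satisfy one of finitely many fixed
polynomial differential systems, and $|\sigma w_0|\leq e^{C\Lambda}$. We can
therefore choose $C_2$, independent of $m$ and $x$, so that they are
holomorphic on \eqref{eq:polydisc} and stay within $e^{-\Lambda}$ of their
initial values. In particular, $s_i$ is close to $0$ and $D_0^\sigma(s_i)$ is
close to $1$.

Let $l=l(\sigma,j)$. By \eqref{eq:indices}, $z_l^\sigma(w)$ equals $x_j$ at
$\tau=0$, and its modulus is at most $2e^{-\delta\Lambda}$ throughout. At this
argument,
\[
 |\f-\f_i|\leq(Ce^{-\delta\Lambda})^{J_i}
 \leq e^{-\delta\Lambda J_i/2}\leq Q_i^{-3}.
\]
When $u_i=0$, \eqref{eq:first-integral} gives
$R_l^\sigma(w,s_i)\,\f(z_l^\sigma(w))=\f(x_j)$ exactly. Applying $\sigma$ to
\eqref{eq:targets} restores the coefficients of $\mathsf M$. Hence, on the
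whole polydisc,
\begin{equation}\label{eq:same-target}
 M_{\sigma,i}^\sigma(w,s_i)=D_0^\sigma(s_i)\bigl(M_0+O_x(Q_i^{-3})\bigr).
\end{equation}
The same invertible matrix $M_0$ occurs for every $\sigma$.

Define $U_i$ by $X_i=M_{\sigma,i}^\sigma(w,s_i)U_i$. We have $|X_i|=O_x(Q_i)$
and $|L_j(X_i)|=O_x(A_{ij})$. Since $A_{ij}\geq Q_i^{-1}$,
\eqref{eq:same-target} yields
\[
 |U_{ij}|=O_x(A_{ij}+Q_i^{-2})=O_x(A_{ij}).
\]
Now use the conjugate of \eqref{eq:expansion}. The atypical terms vanish.
Every other term has $|U^\alpha|\leq\exp(C_xd_1-\eps_1mH)$. The matrices
\eqref{eq:same-target} are bounded by $C_x$, and $|t|\leq e^{C\Lambda}$, so
\[
 \log\sum_\alpha|c_{\sigma,\alpha}^\sigma(w,s)|
 \leq h(F)+C\Lambda N+C_x(d_1+\log H).
\]
By \eqref{eq:sizes}, it follows that
$\log|\Psi|\leq-\eps_1mH+CH+C_mH/\Lambda$.

Cauchy's inequality on \eqref{eq:polydisc} adds to this exponent at most
\[
 C_2\Lambda|k|+3\sum_iq_i(|\beta_i|+|\gamma_i|)\leq(C_2+3)H,
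\]
because $\wt\kappa\leq1$. Therefore
\begin{equation}\label{eq:upper}
 \log|\sigma\Xi|\leq-\eps_1mH+CH+C_mH/\Lambda\qquad\text{for every }\sigma.
\end{equation}
Comparing \eqref{eq:lower} and \eqref{eq:upper} gives
$\eps_1m\leq C+C_m/\Lambda$. Here $C$ is independent of $m$, and $C_m$ is
independent of $x$. Choosing $\eps_1m>C+1$ and then $\Lambda>C_m$ gives a
contradiction. This proves Proposition~\ref{prop:hyperplanes}.
\qed

\section{From hyperplanes to subspaces}\label{sec:subspaces}
Append the complex conjugates $\bar x_j$ to $x$, and enlarge $K$ to a Galois
field containing $\sqrt{-1}$ and the coefficients of the $f_j$. This changes
$r,d,\delta$ in a bounded way. The forms of Theorem~\ref{thm:main} are now
admissible, and so are their real and imaginary parts. By multilinearity of
the determinant, we can replace each $L_j$ by one of these parts and keep the
forms independent. We may therefore assume that they are real.

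Below, $h(x)$ is large enough for finitely many applications of
Proposition~\ref{prop:hyperplanes}, whose parameters depend only on the fixed
data of Theorem~\ref{thm:main}. Implied constants may depend on the forms.

\subsection{Gaps between successive minima}
For $A_j\in[Q^{-1},Q]$, let $\lambda_1\leq\cdots\leq\lambda_n$ be the
successive minima of $\Z^n$ for the norm $\|b\|=\max_j|L_j(b)|/A_j$. When
$\lambda_k<\lambda_{k+1}$, let $V^{(k)}$ be the span of the integer vectors of
norm at most $\lambda_k$.

We use three classical facts; see \cite[Chapter IV]{schmidt} and
\cite[Section 7.5]{BG}. Minkowski's theorem gives
$\prod_j\lambda_jA_j\asymp1$. By Mahler's theorem, the minima of an exterior
power, for the forms $L_I=\bigwedge_{j\in I}L_j$ and radii
$A_I=\prod_{j\in I}A_j$, are comparable to the products
$\prod_{j\in I}\lambda_j$. They are attained, up to constants, by the exterior
products of vectors attaining the $\lambda_j$. Finally, Davenport's lemma in
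Evertse's form gives an ordering of the forms and integer vectors $y_a$,
spanning the same flag as the minima, with
$|L_j(y_a)|\ll A_j\min(\lambda_j,\lambda_a)$.

\begin{lemma}\label{lem:gap}
Fix $0<\eta<1$, and let $h(x)$ be sufficiently large. For all large $Q$, if
$\lambda_{k+1}\geq Q^\eta\lambda_k$, then $h(V^{(k)})\leq\eta\log Q$.
\end{lemma}

\begin{proof}
Let $\mu_1\leq\cdots\leq\mu_\nu$ be the minima in the exterior power of degree
$n-k$. Then $\mu_\nu/\mu_{\nu-1}\asymp\lambda_{k+1}/\lambda_k$. The first
$\nu-1$ minima span the hyperplane $V^{(k)}\wedge\bigwedge^{n-k-1}\Q^n$, whose
height is $h(V^{(k)})+O(1)$. By Davenport's lemma, for a suitable ordering
$I_1,\ldots,I_\nu$, this hyperplane is spanned by integer vectors $y$ with
\[
 |L_{I_j}(y)|\leq A_j',\qquad A_j'\asymp A_{I_j}\min(\mu_j,\mu_{\nu-1}).
\]
Minkowski's theorem gives $\prod_jA_j'\ll Q^{-\eta}$. Since
$Q^{-1}\ll\lambda_j\ll Q$, we have $Q^{-3n}\leq A_j'\leq Q^{3n}$. Apply
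Proposition~\ref{prop:hyperplanes} with $Q^{3n}$, $nd$ and $\eta/(6n)$ in place
of $Q$, $d$ and $\eps$.
\end{proof}

\subsection{A Liouville inequality}
\begin{lemma}\label{lem:liouville}
Let $h(x)$ be sufficiently large, and let $\xi_1,\ldots,\xi_n$ be real and
admissible. For $a\in\Z^n$, either $a\cdot\xi=0$ or $|a\cdot\xi|\gg|a|^{-n}$.
\end{lemma}

\begin{proof}
We may assume that the $\xi_j$ are linearly independent over $\Q$ and that
$n\geq2$. Put $\eta=1/(20n^4)$. Let $l_j(q)$ be the logarithms of the minima
for the norm
\[
 \|b\|_q=\max\Bigl(e^{-q}|b_n|,\ \max_{j<n}|\xi_nb_j-\xi_jb_n|\Bigr).
\]
Then $\sum_jl_j=-q+O(1)$ and $l_j\leq O(1)$. This norm is uniformly equivalent
to the Euclidean norm contracted by $e^{-q}$ along $\xi$. If $\varphi(V)$ is
the sine of the angle between $\xi$ and a rational subspace $V$, then the
lattice $V\cap\Z^n$ has logarithmic covolume
\begin{equation}\label{eq:covolume}
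 h(V)+\max\bigl(-q,\log\varphi(V)\bigr)+O(1).
\end{equation}

Put $\chi=\limsup_{q\to\infty}(-l_1(q)/q)\geq1/n$. For fixed $b$, a positive
maximum of $-\log\|b\|_q/q$ occurs where the two terms of the norm agree. So
there is a sequence of such pairs $(b,q)$ with $q\to\infty$ and
$-\log\|b\|_q/q\to\chi$. Along it, $\log\|b\|_q=l_1(q)+o(q)$ and
$\varphi(\Q b)\ll e^{-q}$.

Let $k$ be the first index with $l_{k+1}(q)-l_k(q)\geq\eta q$, or put $k=n$ if
there is none. We may assume that $k$ is constant. Put $V=V^{(k)}$, or
$V=\Q^n$ if $k=n$. By \eqref{eq:covolume}, $l_1+\cdots+l_k\geq-q+O(1)$, and
hence
\begin{equation}\label{eq:chi}
 \chi\leq1/k+n\eta.
\end{equation}

Suppose that $k<n$. Then $b\in V$, so $\varphi(V)\ll e^{-q}$. As $\xi$ lies in
no proper rational subspace, $h(V)\to\infty$. Lemma~\ref{lem:gap} gives
$q':=h(V)/(2\eta)\leq q$. At the parameter $q'$, the logarithmic covolume of
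$V$ is $-(1-2\eta)q'+O(1)$. By \eqref{eq:chi}, each of the $k$ logarithmic
minima of $V$ is at least $-(1/k+2n\eta)q'$. Each is therefore at most
$-(1/k-3n^2\eta)q'$. On the other hand,
\[
 l_{k+1}(q')\geq\sum_{j>k}l_j(q')-O(1)\geq-2\eta q'-O(1).
\]
So at $q'$ there is a gap of size at least $\eta q'$ after the $k$th minimum,
and its subspace is $V$. But $h(V)=2\eta q'$, contrary to Lemma~\ref{lem:gap}.

Thus $k=n$. For all large $q$, \eqref{eq:chi} now gives
\[
 l_n(q)\leq-q+(n-1)(1/n+2n\eta)q\leq-q/(n+1).
\]
Given $a\ne0$, some integer vector $b$ with $\|b\|_q\leq e^{-q/(n+1)}$ has
$a\cdot b\ne0$. Consequently
\[
 |\xi_n|\leq|\xi_n\,a\cdot b|
 \leq e^{qn/(n+1)}|a\cdot\xi|+n|a|e^{-q/(n+1)}.
\]
For large $|a|$, choose $q$ so that the last term is $|\xi_n|/2$. This proves
the lemma.
\end{proof}

\subsection{Conclusion}
Let $b$ be a large solution in Theorem~\ref{thm:main}, with all
$L_j(b)\ne0$. Put $Q=|b|^{n+1}$ and $\eps_2=\eps/(2n+2)$. By
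Lemma~\ref{lem:liouville}, $Q^{-1}\leq|L_j(b)|\leq Q$. Round the exponents up
to a fixed finite grid in $[-1,1]$ of mesh at most $\eps_2/n$. This gives
\[
 |L_j(b)|\leq Q^{c_j},\qquad\sum_jc_j\leq-\eps_2.
\]
For the radii $A_j=Q^{c_j}$ we have $\|b\|\leq1$ and
$\lambda_n\gg Q^{\eps_2/n}$. So there is $k<n$ with $b\in V^{(k)}$ and
$\lambda_{k+1}/\lambda_k\gg Q^{\eps_2/n^2}$. It remains to show that only
finitely many subspaces $V^{(k)}$ occur.

Choose $0<\eta<1$ with $(2^n+1)\eta<\eps_2/n^2$. By Lemma~\ref{lem:gap}, the
Pl\"ucker vector $p$ of $V^{(k)}$ satisfies $|p|\leq Q^\eta$. By
Lemma~\ref{lem:liouville}, every nonzero $L_I(p)$ satisfies
\[
 Q^{-2^n\eta}\ll|L_I(p)|\ll Q^\eta.
\]
Consider two solutions with the same $(c_j)$, the same $k$, and the same set
$\{I:L_I(p)=0\}$. Denote their data by $(Q,p)$ and $(Q',p')$, with
$Q\leq Q'$. In the exterior norm attached to $Q'$,
\[
 \|p\|\ll(Q')^{(2^n+1)\eta}\,\|p'\|.
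\]
By Mahler's theorem, every integer vector not proportional to $p'$ has norm
$\gg(Q')^{\eps_2/n^2}\|p'\|$. Hence $p=\pm p'$ when $Q'$ is large. There are
only finitely many classes of solutions, so finitely many subspaces suffice.
Theorem~\ref{thm:main} follows.
\qed

\part{Consequences}\label{part:consequences}
\section{Linear forms, Mahler exponents, and logarithms}
\label{sec:consequences}
Keep the notation of Theorem~\ref{thm:main}. Write $\mathcal V(x)$ for the
space of polynomials over $K$ of degree at most $d$ in the values $f_j(x_j)$.
In the first two corollaries, $x$ is $\delta$-small and $h(x)$ is large in
terms of $f_1,\ldots,f_r,n,d,\delta,\eps$.

\begin{corollary}[Linear independence measure]\label{cor:linear}
If $\xi_1,\ldots,\xi_n\in\mathcal V(x)$ are linearly independent over $\Q$,
then there is $c>0$ such that
\begin{equation}\label{eq:linear}
 |b_1\xi_1+\cdots+b_n\xi_n|
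 \geq\frac{c\,|b|^{1-\eps}}{\prod_j\max(1,|b_j|)}
 \qquad(0\ne b\in\Z^n).
\end{equation}
\end{corollary}

\begin{proof}
Use induction on $n$, the case $n=1$ being clear. We may assume $|b_n|=|b|$.
Apply Theorem~\ref{thm:main} to $X_1,\ldots,X_{n-1}$ and $\sum_j\xi_jX_j$. The
vectors violating \eqref{eq:linear} with $c=1$ lie in finitely many rational
hyperplanes. On each of them, eliminate one coordinate. This changes $|b|$ by
a bounded factor and leaves $n-1$ independent coefficients in
$\mathcal V(x)$. The induction hypothesis gives \eqref{eq:linear} there.
\end{proof}

Mahler's exponent $w_n(\xi)$ is the supremum of the $\nu$ for which
$0<|P(\xi)|<|P|^{-\nu}$ holds for infinitely many $P\in\Z[X]$ of degree at most
$n$. Here $|P|$ is the norm of the coefficient vector. For real irrational
$\xi$ we have $\mu(\xi)=w_1(\xi)+1$. For real transcendental $\xi$,
Dirichlet's theorem gives $w_n(\xi)\geq n$.

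\begin{corollary}[Irrationality and Mahler exponents]\label{cor:mahler}
Let $\xi$ be a quotient of two nonzero elements of $\mathcal V(x)$. Then
$w_n(\xi)\leq n+\eps$. If $\xi$ is real and irrational, then
$2\leq\mu(\xi)\leq2+\eps$.
\end{corollary}

\begin{proof}
Write $\xi=\xi_1/\xi_2$. Apply Corollary~\ref{cor:linear}, with $nd$ in place
of $d$, to a $\Q$-basis chosen among the $n+1$ numbers $\xi_1^j\xi_2^{n-j}$.
The second assertion is the case $n=1$.
\end{proof}

For example, let $f$ be a polylogarithm, or a Gauss hypergeometric function
with rational parameters, and let $\zeta\ne0$ be a fixed algebraic number.
Then $w_n(f(\zeta a/b))\leq n+\eps$ for all large integers $b$ and
\emph{all} integers $a$ with $0<|a|\leq b^{1-\delta}$.

\begin{corollary}[Logarithms of algebraic numbers]\label{cor:logs}
Fix $n,d,\delta,\eps$. Let $\alpha_1,\ldots,\alpha_n$ be multiplicatively
independent positive algebraic numbers of degree at most $d$. Suppose that
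$(\alpha_j-1)_j$ is $\delta$-small and has sufficiently large height. Then
\eqref{eq:linear} holds with $\xi_j=\log\alpha_j$. In particular,
\[
 |b_1\log\alpha_1+\cdots+b_n\log\alpha_n|\geq c\,|b|^{-(n-1)-\eps}.
\]
Moreover, $\mu(\log\alpha_j)\leq2+\eps$, and
$\mu(\log\alpha_j/\log\alpha_k)\leq2+\eps$ for $j\ne k$.
\end{corollary}

\begin{proof}
Take $f_j(z)=\log(1+z)$ and $x_j=\alpha_j-1$ in the preceding corollaries.
The logarithms are irrational by the Hermite--Lindemann theorem.
\end{proof}

The exponent $n-1$ is that of Dirichlet's theorem. Apart from the fixed
$\eps$, the right side of \eqref{eq:linear} has the dependence on the $b_j$
conjectured by Lang and Waldschmidt \cite{lang}.

\section{Scope and effectivity}\label{sec:scope}
The two hypotheses on $x$ have different roles. Smallness makes the
truncation orders satisfy $d_iJ_i\leq CN$. Large height keeps $w_0$ outside
$W^*$, and makes the height $C_mN$ of the jet polynomials negligible beside
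$H$. The degree of the field and the constant $\delta$ affect the choice of
$m$, and through it $h_0$, but not the final exponent.

As $\eps$ decreases, $m$ and $h_0$ increase. For a fixed transcendental value
the argument therefore gives a bound close to the conjectured exponent, and
not equality. It does not apply to $\log3/\log2$ or to the logarithm of the
golden ratio, and it does not contain the exact result of \cite{LJZ} for
rational arguments.

The constant $c$ in \eqref{eq:linear} is ineffective, because the proof needs
$m$ exceptional hyperplanes at separated scales. We obtained $h_0$ by passing
to a generic subsequence and give no numerical value for it.

\end{document}
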